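\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amssymb,amsthm,geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{defi}[theorem]{Definition}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\graph}{graph}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}

\title{Homoclinic Solutions and Expansive Diffeomorphisms\\ on All Closed Manifolds of Large Dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that every closed smooth manifold of sufficiently large dimension carries a quasi-Anosov diffeomorphism isotopic to the identity. Hence in large dimensions there is no topological obstruction to the existence of an expansive diffeomorphism, and every closed manifold occurs as a hyperbolic set. The proof treats the derivative as a family of asymptotically hyperbolic difference equations and reverses the index bundle argument that forces such families to have homoclinic solutions.
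\end{abstract}

\section{Introduction}
This paper is concerned with the question of which closed manifolds carry expansive dynamics. A homeomorphism of a compact metric space is \emph{expansive} if, for some $\delta>0$, no two distinct points stay $\delta$-close under all forward and backward iterates.

Orientable surfaces of positive genus have such maps \cite{OR}, and the two-sphere has none \cite{Hiraide,Lewowicz}. In higher dimensions the standard examples are Anosov diffeomorphisms, products, and the quasi-Anosov diffeomorphism of Franks and Robinson on a connected sum of two three-tori \cite{FR}, which is the closest predecessor of our construction. Strong topological restrictions hold under additional hypotheses \cite{ABP,FRH,RUV,Shiraiwa}. The existence question has been recorded as open already for spheres \cite{Artigue,CFY}. A related problem of Hirsch \cite{Hirsch} asks for the topology of hyperbolic sets, and it was solved in \cite{FRH} for those that are closed three-manifolds. We show that, in large dimensions, every closed smooth manifold has an expansive diffeomorphism and occurs as a hyperbolic set.

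Our starting point is the work of Skiba and Waterstraat \cite{SW} on families of asymptotically hyperbolic systems
\begin{equation}\label{lin}
v_{j+1}=a_j(x)v_j,\qquad j\in\Z.
\end{equation}
They compute the index bundle of such a family as the difference $[E^s(+\infty)]-[E^s(-\infty)]$ of the asymptotic stable bundles, and they use its nontriviality to force homoclinic solutions. A diffeomorphism $f$ is quasi-Anosov precisely when the family with $a_j(x)=Df(f^jx)$ has no nonzero bounded solution. We therefore use their idea in the opposite direction, and arrange the asymptotic bundles so that no homoclinic solution is forced.

The argument has three parts. First, if the Fredholm index of \eqref{lin} is negative along all connecting orbits, then homoclinic solutions that can be removed by a homotopy of the linear family can also be removed by an isotopy of $f$. Second, we construct a linear family without bounded solutions over a gradient-like flow on an arbitrary manifold. Its stable bundles are nested, so that the index bundle is the negative of a vector bundle. The nesting fails near a set of bounded dimension, where we introduce new rest points that intercept the bad orbits. Third, we replace the rest points by hyperbolic sets that have the prescribed stable bundles.

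Section 2 states the results, and Section 3 proves the isotopy theorem. Section 4 constructs the local models, and Section 5 shows how to insert them. The linear family is built in Section 6, and the main theorem is proved in Section 7. Section 8 contains some final comments.

Manifolds and diffeomorphisms are $C^\infty$. Cohomology of compact sets is \v Cech cohomology. We write $\langle\cdots\rangle$ for a linear span.

\section{The Main Theorem and some Corollaries}
Let $f$ be a diffeomorphism of a closed $n$-manifold $M$. A \emph{cocycle} over $f$ is a continuous family of isomorphisms $a(x):T_xM\to T_{fx}M$. It is \emph{quasi-hyperbolic} if $v_{j+1}=a(f^jx)v_j$, $j\in\Z$, has no nonzero bounded solution for any $x$. The map $f$ is \emph{quasi-Anosov} if $Df$ is quasi-hyperbolic.

\begin{theorem}\label{main}
There is $n_0$ such that every closed manifold of dimension $n\ge n_0$, orientable or not, has a quasi-Anosov diffeomorphism isotopic to the identity.
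\end{theorem}

Ma\~n\'e proved that the quasi-Anosov diffeomorphisms form the $C^1$-interior of the expansive ones \cite{Mane1}. He also proved that each of them is the restriction of a diffeomorphism of a larger manifold to a submanifold that is a hyperbolic set \cite{Mane2}. This gives two consequences.

\begin{cor}
Every closed manifold of dimension at least $n_0$ has a nonempty $C^1$-open set of expansive diffeomorphisms isotopic to the identity.
\end{cor}

\begin{cor}
Every closed manifold of dimension at least $n_0$ embeds smoothly as a hyperbolic set of a diffeomorphism.
\end{cor}

A \emph{Morse decomposition} is a finite ordered family of disjoint compact invariant sets, the \emph{Morse sets}, such that every other orbit has its $\alpha$-limit set in one of them and its $\omega$-limit set in a later one. We say that the orbit \emph{starts} and \emph{ends} in these sets. There is then a continuous Lyapunov function that is constant on each Morse set, respects the order, and decreases strictly along all other orbits \cite{Conley}. If $a$ is hyperbolic over a Morse set, the \emph{index} of the set is the rank of the unstable bundle, which we require to be constant.

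\begin{defi}
The pair $(f,a)$ is \emph{graded} if $a$ is hyperbolic over the Morse sets and every other orbit ends at a strictly larger index than it starts. The map $f$ is graded if $(f,Df)$ is. A homotopy of cocycles is \emph{admissible} if all its members are hyperbolic over the Morse sets.
\end{defi}

\begin{theorem}\label{real}
If $f$ is graded and $Df$ is admissibly homotopic to a quasi-hyperbolic cocycle, then $f$ is isotopic to a quasi-Anosov diffeomorphism.
\end{theorem}

\section{The Removal of Homoclinic Solutions}
\subsection{Bounded solutions and the index}
Let $E^+_x$ and $E^-_x$ be the spaces of initial values at $x$ of solutions that are bounded in forward and in backward time, respectively.

We often use the following \emph{limit argument} (cf.\ \cite{SS,Mane2}). Given a sequence of nonzero bounded solutions, normalise each to have supremum $1$ and shift time so that $|v_0|\ge1/2$. A subsequence then converges termwise to a nonzero bounded sequence.

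\begin{lemma}\label{open}
Quasi-hyperbolicity persists under uniformly small perturbations of the map and the cocycle. This also holds for noninvertible maps and cocycles on compact spaces, with solutions taken along full orbits. For a quasi-hyperbolic cocycle on $M$, the sets $E^\pm\subset TM$ are closed.
\end{lemma}
\begin{proof}
Persistence follows from the limit argument. Next, there is $C$ such that $\sup_{j\ge0}|v_j|\le C|v_0|$ on $E^+$. Otherwise the times at which half the supremum is reached would tend to infinity, and the limit argument would give a nonzero bounded solution. Hence $E^+$ is closed, and likewise $E^-$.
\end{proof}

If an orbit starts at index $u$ and ends at index $u'$, then \eqref{lin} has exponential dichotomies on both half-lines \cite{Palmer}, and
\begin{equation}\label{index}
\dim E^-_x=u,\qquad \dim E^+_x=n-u'.
\end{equation}
Its Fredholm index is thus $u-u'$, as in the index formula of \cite{SW}. A pair is graded when all these indices are negative.

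We shall also use the following observation. \emph{If the cocycle preserves a splitting along an orbit, and each summand is contracted at the start or expanded at the end, then there is no nonzero bounded solution along that orbit.}

\subsection{Proof of Theorem \ref{real}}
Let $\Omega$ be the union of the Morse sets. Merge Morse sets of equal index, order them by index, and fix a Lyapunov function $\mathcal L$. Let $a^t$ be the given homotopy, with $a^0=Df$.

\subsubsection*{Step 1: A homotopy that is constant near $\Omega$}
Take a Lipschitz function $\chi$ with values in $[0,1]$, equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty]$. Put $t_i(x)=\chi(-i^{-1}\log d(x,\Omega))$. Since $f$ is bi-Lipschitz, $|t_i\circ f-t_i|=O(1/i)$.

The cocycle $a^{t_i(x)}(x)$ is quasi-hyperbolic for large $i$. Otherwise the limit argument would give a nonzero bounded solution of a fixed $a^t$, where either $t=1$ or the orbit lies in $\Omega$.

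Write this cocycle as $Df\circ A$. Then $A$ is an automorphism of $TM$, homotopic to the identity with compact support in $M\setminus\Omega$. Each orbit meets this support finitely often. We may therefore rescale $A$ and the homotopy to have determinant $1$.

\subsubsection*{Step 2: Factorisation into shears}
Cover the support by finitely many coordinate balls $B$ with
\begin{equation}\label{wander}
\max_{f(\bar B)}\mathcal L<\min_{\bar B}\mathcal L.
\end{equation}
As in \cite{Vaserstein}, $A$ is a finite product of shears $I+\sigma\,\partial_p\otimes dx_q$, where $p\ne q$ and $\sigma$ is continuous with compact support in one of the balls.

Indeed, subdividing the homotopy writes $A$ as a product of factors $\exp X$ with $X$ small and traceless. A partition of unity splits each factor into factors supported in single balls. Gaussian elimination reduces these to matrices $\diag(\tau,\tau^{-1})$ with $\tau$ near $1$. In terms of elementary matrices,
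\[
\diag(\tau,\tau^{-1})=E_{21}(-\beta/\tau)E_{12}(\alpha)E_{21}(\beta)E_{12}(-\alpha/\tau),
\]
where $\alpha=|\tau-1|^{1/2}$ and $\beta=\operatorname{sgn}(\tau-1)\alpha$.

\subsubsection*{Step 3: Realising one shear}
Suppose that $Df\circ S\circ A'$ is quasi-hyperbolic, where $S$ is such a shear in $B$. We find an arbitrarily $C^0$-small diffeomorphism $\phi$, supported in $B$ and isotopic to the identity, such that $D(f\phi)\circ A'$ is quasi-hyperbolic. The inequalities \eqref{wander} persist, so $f\phi$ is again graded with Lyapunov function $\mathcal L$. The theorem then follows by induction on the number of shears.

Orbits meet $\bar B$ at most once. For $x\in\bar B$ put $P^-_x=A'E^-_x$ and $P^+_x=Df^{-1}E^+_{fx}$. These families are closed and do not depend on $S$ or $\phi$. We know that $SP_x^-\cap P_x^+=0$, and we need
\begin{equation}\label{need}
D\phi(P^-_x)\cap P^+_{\phi(x)}=0.
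\end{equation}

Consider the open set
\[
\mathcal R=\{(x,w):\ dx_q(w)=0,\ (I+w\otimes dx_q)P^-_x\cap P^+_x=0\}.
\]
The complement of its fibre in $\ker dx_q=\R^{n-1}$ is the set of differences of points of the affine slices $P_x^\pm\cap\{dx_q=1\}$. By \eqref{index} and the grading, this is empty or affine of dimension at most $n-3$. So each fibre is connected and has convex hull $\R^{n-1}$. Moreover, $\mathcal R$ has the compactly supported section $\sigma\partial_p$.

For an open relation with these properties, the basic lemma of convex integration \cite[\S2.4.1]{Gromov} gives a smooth family of $1$-periodic loops $\gamma(x,\cdot)$ in $\mathcal R_x$ with mean zero, which vanish for $x$ near $\partial B$. Set
\[
\phi(x)=x+\frac1i\int_0^{ix_q}\gamma(x,s)\,ds,\qquad\text{so that}\qquad
D\phi=I+\gamma(x,ix_q)\otimes dx_q+O(1/i).
\]
This map preserves the hyperplanes $x_q=\text{const}$, and for large $i$ it is $C^1$-close to the identity on each of them. It is therefore a diffeomorphism, and scaling the integral gives an isotopy to the identity. Since the graph of $\gamma$ is a compact subset of $\mathcal R$ and $P^\pm$ are closed, \eqref{need} holds for large $i$.\qed

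\section{Plugs}
Fix $\lambda>1$ and let $L(y,x)=(y/\lambda,\lambda x)$ on $\R^l\times\R^{l'}$. A \emph{plug} is a diffeomorphism $G$ that is isotopic to $L$ through diffeomorphisms equal to $L$ outside a box $\{|y|,|x|\le R\}$. It comes with a Morse decomposition of its set $K$ of bounded orbits into hyperbolic sets, each declared \emph{visible} or \emph{hidden}.

Let $C\subset\R^l\setminus0$ be a nonempty open cone. The plug is \emph{adapted to $C$} if every bounded forward orbit of a point with $|y|>R$ and $y\notin C$ ends in a visible set.

Conjugating a cocycle by a bundle automorphism homotopic to the identity is an admissible homotopy and preserves quasi-hyperbolicity. Over a contractible base we can thus move an invariant splitting to any other splitting with the same ranks. Admissible homotopies also pass to iterates.

\subsection{From traps to plugs}
A \emph{trap} is an open embedding $g:O\to O$ of a manifold with relatively compact image. Its attractor is $K=\bigcap_j g^j(O)$.

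\begin{lemma}\label{ball}
Let $g$ be a trap with a null-homotopic iterate, and let $l=\dim O+1\ge5$. Put $g'(o,t)=(g(o),t/2)$ on $O\times(-1,1)$. There is a smooth closed ball $D$ with $K\times0$ in its interior, which we identify with the unit ball of $\R^l$, such that:
\begin{itemize}
\item[(i)] an even iterate of $g'$ maps $D$ into its interior and extends to a diffeomorphism $\gamma$ of $\R^l$, compactly isotopic to $y/\lambda$, all of whose orbits enter $D$;
\item[(ii)] if $\mathcal O=g^{-1}(\mathcal O)$ is nonempty, open and connected, and $C$ is a nonempty open cone, then the extension can be chosen so that all sufficiently distant points outside $C$ are carried into $D\cap(\mathcal O\times(-1,1))$.
\end{itemize}
\end{lemma}
\begin{proof}
The inclusions $g^{i+j}(O)\subset g^i(O)$ are null-homotopic for large $j$, so $K$ is cell-like. A cell-like compactum in a manifold $O$ of dimension at least four is cellular in $O\times\R$ (\cite{McMillan}, \cite[\S18]{Daverman}). Thus $K\times0$ has a neighbourhood homeomorphic to $\R^l$. This neighbourhood is diffeomorphic to $\R^l$ because $l\ge5$ \cite{Stallings}, which gives $D$.

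A large even iterate maps $D$ into its interior and preserves orientation. By the disc theorem it equals $h(y/\lambda)$ on $D$, where $h$ is isotopic to the identity with support in the interior of $D$. This formula defines $\gamma$.

For (ii), join a point of $\mathcal O\times(0,1)$ to its image under the chosen iterate by a path in that set. Move the path forward into $D$, and then backward by $\gamma$ into the linear region. It gives a generating loop of $(\R^l\setminus0)/\lambda^{\Z}=S^{l-1}\times S^1$. This loop lies in the open set of orbits that have the required property.

By general position, an ambient isotopy carries a nearby embedded loop to the image of a ray. A further isotopy expands a thin tube around it until the tube contains the complement of $C$. Lift the isotopy, cut it off so that it fixes $D$, and conjugate $\gamma$ by it.
\end{proof}

A self-map of a finite connected complex has a null-homotopic iterate if the direct limits of $\pi_1$ and of reduced homology under the map vanish. Indeed, its telescope is then contractible.

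\subsection{A plug of small index}
\begin{prop}\label{small}
For some $m\ge10$ there is a graded plug $\beta$ with $(l,l')=(m,0)$ and $\lambda=2$ whose indices lie in $[2,6]$. On a ball around $K$, the derivative $D\beta$ is admissibly homotopic to a cocycle that is quasi-hyperbolic over $K$, preserves $\R\oplus\R^{m-1}$ with positive determinants, and expands $\R$.
\end{prop}

\subsubsection*{Step 1: A self-map of a complex}
Let $T=\R^2/\Z^2$. Form $Q$ from $T$ by attaching $T\times[0,1]$ along $(z,0)\mapsto z$ and $(z,1)\mapsto2z$, and then attaching a disc along the loop $0\times[0,1]$. The complex $Q$ is simply connected, and its reduced homology is $\Z/3$, generated by $[T]$.

Let $\kappa(\theta)=\min(1,\max(0,2\theta-\frac12))$. Define $q_N:Q\to Q$ by $Nz$ on $T$ and by $(Nz,\kappa(\theta))$ on $T\times[0,1]$. On the unit disc let $q_N(\zeta)=2\zeta$ for $|\zeta|\le\frac12$. On the remaining collar use a homotopy in the boundary circle from the identity to $\kappa$, stationary near the boundary.

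On the Klein bottle $\mathbb K=T/((x,y)\sim(x+\frac12,-y))$ take the map $[x,y]\mapsto[3x,4y]$. It triples the embedded circles $\iota(x)=[x,\frac13]$ and $\iota'(x)=[\frac x2,0]$. Let
\[
Z=(T\times\mathbb K^2)\cup(Q\times T)\cup Q.
\]
Here $T\times T\subset Q\times T$ is attached by $\mathrm{id}\times\iota\times\iota$, and $T\subset Q$ is attached by $0\times\iota'\times\iota'$. Define $p:Z\to Z$ by multiplication by $6$ and the two Klein bottle maps on the first part, by $q_6\times3$ on the second, and by $q_3$ on the third.

The group $\pi_1Z=(\Z/2)^2$ is generated by the two $y$-circles, and $p$ kills it. Now pass to direct limits in homology. Then $Q$ is acyclic and $\tilde H_*(T)$, in the first two parts, is a $\Z[1/2]$-module. Since $\iota$ is a $\Z[1/2]$-homology equivalence, Mayer--Vietoris shows that the union of the first two parts has the homology of $0\times\mathbb K^2$. The map $\iota'$ is a homology equivalence in the limit, so attaching the last part gives an acyclic space. Hence an iterate of $p$ is null-homotopic.

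Filter $Z$ by $Z_6=T\times\mathbb K^2\subset Z_5\subset\dots\subset Z_2=Z$, adding in turn $T\times(0,1)\times T$, the open disc times $T$, $T\times(0,1)$, and the last open disc. Put $Z_7=\emptyset$. Then $p^{-1}(Z_u)$ is a neighbourhood of $Z_u$, and $S_u=Z_u\setminus Z_{u+1}$ is a $u$-manifold. The maximal invariant sets $\Omega_u\subset S_u$ are
\[
Z_6,\qquad T\times\tfrac12\times T,\qquad 0\times T,\qquad T\times\tfrac12,\qquad 0,
\]
and $Dp$ expands $TS_u$ over $\Omega_u$.

\subsubsection*{Step 2: A matrix cocycle}
We embed $TS_u|_{\Omega_u}$ in $\R^{10}=\R^4\oplus\R^3\oplus\R^3$. For $u\le5$ use the first $u$ coordinates. For $u=6$ send the directions of $T$ and the two $x$-directions to $\R^4$. Send each $\partial_y$ to the unit vector along
\[
(\sin2\pi y,\ (1+2\cos2\pi y)e^{2\pi ix})\in\R\oplus\C
\]
in its own copy of $\R^3$. This vector never vanishes, changes sign under the deck transformation, and equals $e_1$ on $y=\frac13$.

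Transport $Dp$ by these embeddings and extend it by zero on the orthogonal complements. This gives matrices $b$ on $\bigcup\Omega_u$ with four scalar blocks and two $3\times3$ blocks. Extend the blocks continuously over $Z$ so that:
\begin{itemize}
\item the scalar blocks are positive off $\bigcup\Omega_u$, and the first is at least $2$ everywhere;
\item the first $3\times3$ block is $\diag(\mu,0,0)$ with $\mu>0$ on the closure of $S_5$.
\end{itemize}
Consider a bounded solution along a full orbit starting in $\Omega_u$. Its components in the blocks that vanish on $\Omega_u$ are zero. Any other nonzero component stays nonzero and eventually grows exponentially; for $u=5$ this uses that the orbit stays in the closure of $S_5$. Thus $b$ is quasi-hyperbolic.

\subsubsection*{Step 3: Thickening}
Embed $Z$ in some $\R^{m_1}\times0\subset\R^{m_1}\times\R^{10}$, smoothly on a neighbourhood of each $\Omega_u$ in $S_u$. Let $r:W\to Z$ retract a compact neighbourhood, and extend $b$ by $b\circ r$. The sets $W_u=(pr)^{-1}(Z_u)$ are mapped by $pr$ into their interiors, and the maximal invariant set of $W_u\setminus W_{u+1}$ is $\Omega_u$.

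Near $\Omega_u$ the map $pr$ takes values in $S_u$. By a small modification there, with values in $S_u$ and stationary on $S_u$, we make it equal to $p\pi_u$ near $\Omega_u$, where $\pi_u$ is the normal projection to $S_u$. The maximal invariant sets do not change. Approximate the result by a smooth map $P$ that agrees with it near $\bigcup\Omega_u$. For a close approximation these sets again do not change. By Lemma \ref{open}, $b$ is quasi-hyperbolic over $P$.

Let $j_t$ interpolate linearly between the embeddings of $TS_u|_{\Omega_u}$ in $\R^{m_1}$ and in $\R^{10}$. Each $j_t$ is injective. Define $b^t$ over $\Omega_u$ as $j_tDp\,j_t^{-1}$ on the image of $j_t$ and as zero on its orthogonal complement. By Tietze's theorem this extends to a homotopy of matrix functions on $W$ from $DP$ to $0\oplus b$.

On the product of $\operatorname{int}W$ with the open unit ball, consider the H\'enon-type map and the invertible cocycles
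\begin{equation}\label{henon}
g(x,w)=(P(x)+\varepsilon w,\varepsilon x),\qquad
\begin{pmatrix}b^t&\varepsilon I\\ \varepsilon I&0\end{pmatrix}.
\end{equation}
For small $\varepsilon$, the map $g$ is a trap with a null-homotopic iterate. The $W_u$ give it a Morse decomposition whose sets tend to $\Omega_u\times0$ as $\varepsilon\to0$. By the cone criterion, all the cocycles in \eqref{henon} are hyperbolic of index $u$ over these sets. The one with $t=0$ is $Dg$.

At $t=1$ the first scalar block $b_1\ge2$ gives a $2\times2$ summand. We deform it through the invertible matrices
\[
\begin{pmatrix}b_1&s\varepsilon\\s\varepsilon&-(1-s)\varepsilon\end{pmatrix},\qquad 1\ge s\ge0.
\]
For small $\varepsilon$ this homotopy is admissible, and its end is quasi-hyperbolic by Lemma \ref{open}. The end has a trivial expanding line as a summand. Lemma \ref{ball}(i) now proves Proposition \ref{small}.\qed

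\subsection{Plugs of large index}
\begin{prop}\label{large}
Let $r\ge3$, $\sigma\ge8$ and $d\ge m(r+2)$. There are graded plugs of two types, with constant splittings $T_1\oplus T_2\oplus T_3\oplus T_4$:
\[
\begin{array}{c|c|c}
\text{type}&(l,l')&\text{ranks of }T_1,T_2,T_3,T_4\\\hline
\mathrm I&(d+\sigma+m,\,0)&r,\quad d+1-r,\quad m-1,\quad\sigma\\
\mathrm{II}&(d+\sigma,\,m)&r,\quad d+m-r,\quad 0,\quad\sigma
\end{array}
\]
They can be adapted to any nonempty open cone, and all their indices exceed $r$. On a compact convex neighbourhood $\mathcal D$ of $K$, the derivative is admissibly homotopic to a block diagonal cocycle $b$ whose blocks have positive determinants. Over $K$ this cocycle is quasi-hyperbolic, expands $T_1$ and contracts $T_4$. Over the visible sets it also expands $T_2$.
\end{prop}

\subsubsection*{Step 1: A torus bundle}
We use a mapping torus in the manner of Cappell and Shaneson \cite{CS}. Let $A\in GL(d,\Z)$ be the companion matrix of $t^d-3t^{d-1}+(-1)^{d+1}$. Then $\det A=-1$. By Rouch\'e's theorem, $d-1$ eigenvalues lie inside the unit circle and one lies outside. Hence no nonempty product of distinct eigenvalues is $1$, and
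\[
N=\prod_{j=1}^d|\det(\Lambda^jA-I)|
\]
is a positive even integer.

Let $h$ be the time-one map of $\dot\zeta=\zeta(1-|\zeta|^2-i\operatorname{Im}\zeta)$ on $\Delta=\{|\zeta|<2\}$. It has a source at $0$, a saddle at $-1$ and a sink at $1$. Over $\Delta\setminus0$ take the flat bundle with fibre $T^d\times(-1,1)$ and monodromy $A\oplus(-1)$. Its vertical tangent bundle along the zero section is orientable, hence trivial. So for a small ball $B\subset\R^{d+1}$ we can glue $\Delta\times B$, by the fibrewise exponential map, to the part of the bundle over $|\zeta|>\frac12$. Call the resulting manifold $O_1$.

We define a local diffeomorphism $p:O_1\to O_1$ over $h$. Choose $\rho<\frac12$ such that $|h(\zeta)|>\frac12$ for $|\zeta|\ge\rho$. The fibre maps are as follows.
\begin{itemize}
\item Over $|\zeta|>\frac12$, use parallel transport composed with $N\oplus\frac12$.
\item Over $\rho\le|\zeta|\le\frac12$, interpolate through linear maps to $y/2$. This is possible because the transport time can be shrunk to zero. For small $B$ the images lie in $O_1$ and these fibre maps are injective.
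\item Over $|\zeta|\le\rho$, pass by an isotopy of embeddings $\bar B\to B$ to a rescaled product of $r$ copies of $\beta$ with a linear contraction. This product is used near $\zeta=0$.
\end{itemize}
By the Wang sequence, $\tilde H_j(O_1)$ is a quotient of $\operatorname{coker}(\Lambda^jA-I)$ for $j\ge1$, and $p$ multiplies it by $N^j$. The same holds for $\pi_1(O_1)$, with $j=1$. So an iterate of $p$ is null-homotopic.

For small $\eta>0$, the function $\sum_j\eta^je^{2\pi iy_j}$ on $T^d$ uniformly separates the points in each fibre of multiplication by $N$. Using two trivialising sectors and cut-off functions, we obtain a small smooth map $e:O_1\to\C^2$ that uniformly separates the points in each fibre of $p$. As for Smale's solenoid \cite{Smale}, $(o,w)\mapsto(p(o),e(o)+\varepsilon w)$ is then a trap on $O_1\times\{|w|<1\}$ for small $\varepsilon$. Multiply it by a linear contraction in $\sigma-8$ variables, and call the result $g:O\to O$. With the extra variable of Lemma \ref{ball}, the dimension is $d+\sigma$.

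\subsubsection*{Step 2: Indices and the cocycle}
Form the skew product $(g(o),\beta_\zeta(x))$ on $O\times\R^m$, using the isotopy of $\beta$ to a linear map.

For type I, let $\beta_\zeta=\beta$ near $\zeta=1$ and $\beta_\zeta(x)=x/2$ near $0$ and $-1$. The Morse sets over $\pm1$ are visible. For type II, let $\beta_\zeta=\beta^{-1}$ near $-1$ and $\beta_\zeta(x)=2x$ near $0$ and $1$. The Morse set over $1$ is visible.

The derivative is block triangular, and the indices lie in the following ranges:
\[
\begin{array}{c|c|c|c}
&\zeta=0&\zeta=-1&\zeta=1\\\hline
\mathrm I&[2r+2,6r+2]&d+1&[d+2,d+6]\\
\mathrm{II}&m+[2r+2,6r+2]&[d+m-5,d+m-1]&d+m
\end{array}
\]
Products and inverses of graded maps are graded, so both skew products are graded.

Scaling the off-diagonal blocks to zero is an admissible homotopy. The diagonal part depends only on $\zeta$, on $x$ and, when $|\zeta|\le\rho$, on $y\in B$. It is therefore pulled back from the contractible space $\Delta\times B\times\R^m$.

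On a ball in each of the three slices $\zeta=0,-1,1$, apply the homotopy of Proposition \ref{small} to every factor $\beta^{\pm1}$. Then conjugate so that the summands form four blocks, of ranks $r$, $d+1-r$, $m-1$ and $\sigma$, as follows.
\begin{itemize}
\item Over $0$, the first block consists of the $r$ expanding lines of the factors $\beta$. The last two blocks are contracted; there are enough contracted directions because $d\ge m(r+2)$.
\item Over $\pm1$, the first two blocks are expanded and the fourth is contracted.
\item In type I, the third block is contracted over $-1$ and is the summand $\R^{m-1}$ of $\beta$ over $1$.
\item In type II, the third block is the summand $\R^{m-1}$ of $\beta^{-1}$ over $-1$ and is expanded over $1$.
\end{itemize}
Up to homotopy, the parameter space consists of the three balls and two arcs. The group of block diagonal matrices with positive determinants is connected, and its fundamental group surjects onto that of $GL^+$. Hence the three homotopies extend to a homotopy that ends at a block diagonal cocycle.

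This cocycle is quasi-hyperbolic over each fixed point of $h$. Along an orbit between two different fixed points, each block is contracted at the start or expanded at the end. So it is quasi-hyperbolic on all bounded orbits. For type II we finally merge the third block into the second.

\subsubsection*{Step 3: Passing to a plug}
For type I, restrict $x$ to a large ball and apply Lemma \ref{ball} to the skew product, with $\mathcal O=\{\zeta\ne0\}$.

For type II, apply Lemma \ref{ball} to $g$, with $\mathcal O=\{\zeta\notin(-2,0]\}$. Over $D$ the corresponding iterate of the skew product has the form $(\gamma(y),\beta'_y(x))$. Change $\beta'_y$ radially at large $|x|$ to have rate $\lambda$, and deform it to $\lambda x$ as $y$ leaves $D$. At still larger $|x|$, deform $\gamma$ to $y/\lambda$. Bounded forward orbits never reach this last region, so their $y$-components are orbits of $\gamma$. This proves Proposition \ref{large}.\qed

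\subsection{A plug with a solenoid}
\begin{prop}\label{circle}
There is a plug with $(l,l')=(5,0)$ and two Morse sets. The first is a hidden Cantor set $J$ of index $2$, over which the derivative is admissibly homotopic to a constant positive diagonal matrix. The second is a visible attractor $\mathcal A$ of index $1$, which has the shape of the dyadic solenoid.

Suppose that finitely many rays are given, with a sign for each, together with an open cone whose closure misses them. Then the plug can be adapted to the cone so that the distant part of each ray is transverse to the cooriented stable hyperplanes of $\mathcal A$, with the given sign.
\end{prop}
\begin{proof}
On $\{|z|\le2\}\subset\C$ let $P(z)=(z/|z|)^2$ for $|z|\ge\frac12$, and let $P(z)=8(z\mp\frac14)$ for $|z\mp\frac14|\le\frac18$. The boundary degrees allow us to extend $P$ over the remaining region with values in the unit circle. Smooth $P$ along the seams and form the trap $g$ of \eqref{henon}.

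Its Morse sets are a horseshoe $J$, on which $Dg$ is constant and complex linear, and an attractor $\mathcal A$. The latter is a nested intersection of thickened circles whose inclusions have degree two. In particular $H^1(\mathcal A;\Z/2)=0$, so its stable and unstable bundles are orientable. Apply Lemma \ref{ball}, working with the basin of $\mathcal A$.

The attractor contains a fixed point $o$ with unstable eigenvalue near $2$. In the proof of Lemma \ref{ball}(ii) we use the loop given by $t\mapsto(o,2^{-t})$. Parametrise either unstable branch of $o$ by $\xi$, with $g(\xi(t))=\xi(t+1)$. For large $\tau$, the invariant curves $t\mapsto(\xi(t-\tau),2^{-t})$ give disjoint loops in a thin tube around the first loop. They are transverse to the stable hyperplanes, and the two branches give opposite signs. After the tube has been expanded, an isotopy inside it carries suitable loops to the given rays.
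\end{proof}

\section{Inserting a Plug}
Let $a$ be a quasi-hyperbolic cocycle over $f$ that is hyperbolic over the sets of a Morse decomposition, and let $Y$ be one of these sets. We write $W^s$ and $W^u$ for local stable and unstable sets, and we make the following assumptions.
\begin{itemize}
\item[(I1)] Near $Y$ there are coordinates $(z,y,x)\in N\times\R^l\times\R^{l'}$, with $Y\subset N\times0$, in which $f=f_0\times L$.
\item[(I2)] Near $Y$, the cocycle $a$ preserves an orthogonal splitting $T_1\oplus\dots\oplus T_4$. It multiplies lengths by $\lambda$ on $T_1,T_2$ and by $1/\lambda$ on $T_3,T_4$.
\item[(I3)] On $W^u(Y)\setminus Y$ we have $E^+\cap(T_1\oplus T_2\oplus T_3)=0$ and $\dim E^+<\rk T_4$.
\item[(I4)] For some $e\in\R^l\setminus0$, we have $E^-\cap(T_2\oplus T_3\oplus T_4)=0$ on $\mathcal Z\setminus Y$, where $\mathcal Z=W^s(Y;f_0)\times\R_{\ge0}e\times0$.
\end{itemize}
If $T_3=0$ and the index increases strictly along orbits leaving $Y$, then (I3) holds automatically.

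Let $G_s$ be the isotopy from $G_0=L$ to a plug $G_1=G$. Let $\chi$ be a cut-off function on $N$ that equals $1$ near $Y$. We \emph{insert} $G$ by setting
\[
f'(z,y,x)=\bigl(f_0(z),\ \varepsilon G_{\chi(z)}(y/\varepsilon,x/\varepsilon)\bigr).
\]
The map $f'$ is isotopic to $f$. We replace $Y$ by its products with the rescaled Morse sets of $G$.

\begin{lemma}\label{insert}
Choose successively a small neighbourhood $\mathcal N_0$ of $Y$, a cut-off $\chi$ with small support, a plug adapted to a thin cone about $e$, and a small $\varepsilon$. Let $a'$ be a cocycle over $f'$ that equals $a$ outside $\mathcal N_0$ and preserves the $T_i$. Assume that:
\begin{itemize}
\item $a'$ expands $T_1$ by at least $\lambda$, and $\|a'|_{T_4}\|$ is at most $1/\lambda$ and at most the smallest singular value of the other blocks;
\item $a'$ is quasi-hyperbolic over $Y\times\varepsilon K$, is hyperbolic over the new Morse sets, and expands $T_2$ over the visible ones.
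\end{itemize}
Then $a'$ is quasi-hyperbolic. Moreover, an orbit that meets $\mathcal N_0$ has the following properties.
\begin{itemize}
\item[(i)] If it ends in an old Morse set, that set has index greater than $n-\rk T_4$.
\item[(ii)] If it starts in an old Morse set, that set has index at most the maximum of $\dim E^-$ on $W^s(Y)\setminus Y$. The index is at most $\rk T_1$ if the orbit ends in one of the new hidden sets.
\end{itemize}
\end{lemma}
\begin{proof}
Fix a small isolating product neighbourhood $\mathcal N$ of $Y$. A Lyapunov function shows that, for small $\mathcal N_0$, every $f$-orbit segment with both ends in $\mathcal N_0$ stays in $\mathcal N$. We arrange that the support of the modification and its image lie in $\mathcal N_0$. All visits of an $f'$-orbit to $\mathcal N_0$ then occur during a single stay in $\mathcal N$.

At the entry point of this stay, if there is one, $E^-$ is the same for $a'$ as for $a$. The same holds for $E^+$ at the exit point. As $\mathcal N_0$ shrinks, the unmodified initial and final parts of the stay become long, and the entry and exit points approach compact subsets of $W^s(Y)\setminus Y$ and $W^u(Y)\setminus Y$. Since $E^\pm$ are closed, their dimensions are upper semicontinuous. This gives (i) and the first part of (ii).

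On $W^s(Y)$ we have $E^+=T_3\oplus T_4$. Hence at entry points $E^-$ makes an angle with $T_3\oplus T_4$ that is bounded below. Let $v=v^1+\dots+v^4$ be a bounded solution.

Suppose first that the orbit leaves $\mathcal N$. By (I3), $|v^1+v^2+v^3|\le C|v^4|$ at the exit, with $C$ independent of $\mathcal N_0$. This inequality propagates backward through the stay. If the stay has no beginning, then $v^4$ grows exponentially in backward time unless $v=0$. If it has a beginning, its long initial part forces $v$ to be almost parallel to $T_3\oplus T_4$ at the entry. Again $v=0$.

Suppose next that the orbit enters at $(z,y,x)$ and never leaves. Then $z\in W^s(Y;f_0)$, $x=O(\varepsilon)$ and $v^1=0$. Condition (I4) holds at all entry points in some fixed neighbourhood of $\mathcal Z$. For these points, $v=0$ and $\dim E^-\le\rk T_1$.

For the other entry points, $y$ has distance bounded below from $\R_{\ge0}e$, so it lies outside the cone. For small $\varepsilon$, the point $z$ has entered $\{\chi=1\}$ for good before $y$ reaches the plug. The orbit therefore ends in a visible set. Its forward bounded vectors lie in $T_3\oplus T_4$, and so $v=0$. This also completes (ii).

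Orbits that stay in $\mathcal N$ for all time lie in $Y\times\varepsilon K$. Orbits that miss $\mathcal N_0$ are unchanged.
\end{proof}

To compare $a'$ with $Df'$ we need one more assumption.
\begin{itemize}
\item[(I5)] The set $Y$ is hyperbolic for $f_0$, with splitting $E^u\oplus E^s$ and $E^s$ trivial. It has no cohomology above degree one, with any local coefficients. The bundles $T_1,T_3,T_4$ are trivial over $Y$. Near $Y$, the pair $(f,a)$ is the fourth power of a pair that satisfies (I1) and (I2) and acts trivially on $H^*(Y;\Z/2)$.
\end{itemize}

\begin{lemma}\label{match}
Assume (I1)--(I5). Let $G$ be a plug of Proposition \ref{large} whose blocks have the ranks of the $T_i$ once $E^u$ is added to the second and $E^s$ to the fourth. Then there is a cocycle $a'$ as in Lemma \ref{insert} that is admissibly homotopic to $Df'$ on $Y\times\varepsilon\mathcal D$. If $a$ is homotopic to $Df$, then $a'$ is homotopic to $Df'$. If $(f,a)$ is graded, so is $(f',a')$.
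\end{lemma}
\begin{proof}
On $Y\times\varepsilon\mathcal D$, the cocycle $Df'$ is admissibly homotopic to $Df_0\oplus b$. Both the splitting of $Df_0\oplus b$ and the splitting (I2) have trivial first, third and fourth summands. The relevant Stiefel manifold is simply connected, so by (I5) an automorphism homotopic to the identity carries one splitting to the other. Conjugate $Df_0\oplus b$ by it.

Transport $a$ blockwise along the small isotopy to a cocycle over $f'$. We claim that the two block diagonal cocycles are blockwise homotopic. Since $b$ is blockwise homotopic to the identity, the obstructions come from comparing $Df_0\oplus I$ with $a$ over $Y$. They lie in $H^0(Y;\Z/2)$ and $H^1(Y;\Z/2)$. Squaring replaces the first nonzero obstruction $\omega$ by $\omega+f^*\omega=0$. Both therefore vanish for a fourth power.

Homotopy extension now gives a block diagonal cocycle that equals the conjugate of $Df_0\oplus b$ on $Y\times\varepsilon\mathcal D$, equals $a$ outside $\mathcal N_0$, and is homotopic to the transported $a$. Multiply its first block by a function $\ge1$ and its fourth by a positive function $\le1$ to obtain the inequalities of Lemma \ref{insert}. This is $a'$.

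The visible indices are at least $\rk(T_1\oplus T_2)$. All new indices exceed $\rk T_1$ and are at most $n-\rk T_4$. The grading therefore follows from (i) and (ii).
\end{proof}

\section{A Quasi-Hyperbolic Cocycle over a Flow}
From now on $M$ is connected, and $n$ is large in terms of $m$.

\subsection{The choice of indices}
A Morse function may need all $n+1$ Morse indices, and fewer than $n$ indices are available to us. We shall therefore give the same index to certain pairs of adjacent levels. Put
\[
c=m(m+1),\qquad \nu=16c,\qquad k_*=\lfloor(n+3c)/2\rfloor,\qquad
\mathcal I=\{c,c+2,\dots,\nu-2\}.
\]
A critical point of Morse index $k$ will have stable rank $s(k)$ and index $u(k)=n-s(k)$, where
\[
s(k)=\begin{cases}
m(k+2),&0\le k<m,\\
s(k-1),&k-1\in\mathcal I,\\
s(k-1)+1,&m\le k<\nu,\ k-1\notin\mathcal I,\\
k-5c,&\nu\le k\le k_*,\\
k-c,&k_*<k\le n-m,\\
n-m(n-k+2),&n-m<k\le n.
\end{cases}
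\]
We have $s(\nu-1)<10c<s(\nu)$. So $s$ increases strictly, except that $s(k)=s(k+1)$ for $k\in\mathcal I$. Furthermore,
\begin{equation}\label{room}
u(k)-k\ge2c\quad(k\le k_*),\qquad k-u(k)\ge2c\quad(k>k_*),
\end{equation}
and $c+s(k)\le\max(k,\nu)$ for $k\le n-m$.

\subsection{The flow}
Take a self-indexing Morse function $\varphi$ with one minimum and one maximum. Take a descending gradient-like field that has the form $\dot x=x$, $\dot y=-y$ near its zeros. Its holonomy across a regular interval of values can be replaced by any isotopic diffeomorphism \cite[Lemma 4.7]{Milnor}. We use this to arrange three properties.

For $k\in\mathcal I$, let $Y_k$ consist of the zeros of Morse indices $k$ and $k+1$ and the orbits joining them. By transversality we may assume that $Y_k$ is a finite graph.

\begin{itemize}
\item[(F1)] Near $Y_k$ the flow is the product of a flow on a manifold $N_k$ with $\dot y=-y$, $\dot x=x$ on $\R^{n-k-5}\times\R^m$. In $N_k$ the zeros are standard, with stable dimensions $5$ and $4$.
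\end{itemize}
To obtain this, split the Morse charts accordingly. Isotopies preserving the attaching and belt spheres move the ends of the edges into the base factors. By \cite[Theorem 5.6]{Milnor}, the holonomy near each edge can then be made linear and diagonal without creating new edges. Its entries on the two fibre factors can be prescribed positive numbers, since signs can be absorbed in the base directions. Make the transit time locally constant, and choose these entries so that the coordinates $y,x$ transported from the two ends agree.

At each zero $p\in Y_k$ of Morse index $k$, choose a vector $e_p$ in its stable space $\R^5\subset N_k$ that does not point along an edge. Let $D_p$ be the flow saturation of the local half-space $\R_{\ge0}e_p\times\R^{n-k-5}\times0$. Fix $e\ne0$, and let $\mathcal Z_k$ be the saturation of $W^s(Y_k;N_k)\times\R_{\ge0}e\times0$.

\begin{itemize}
\item[(F2)] The orbits in $D_p\setminus p$ and $\mathcal Z_k\setminus Y_k$ start at zeros of Morse index at least $n-5$.
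\end{itemize}
Indeed, the $D_p$ meet the level $k+\frac54$ in disjoint closed discs. The set $\mathcal Z_k$ meets it in a compact finite union of manifolds of dimension at most $5$. Shrink the discs into the open dense unstable manifold of the maximum, and then put $\mathcal Z_k$ in general position. We do this for decreasing $k$.

\begin{itemize}
\item[(F3)] Each zero outside the $Y_k$ has a designated orbit. It comes from the maximum if the Morse index is at most $k_*$, and it goes to the minimum otherwise. These orbits are distinct.
\end{itemize}
This follows by small perturbations away from the $Y_k$, which preserve (F2).

\subsection{Nested stable bundles}
The set $\{\varphi\ge k-\frac34\}$ has the homotopy type of a complex of dimension at most $n-k$. By induction we can therefore choose orthonormal vector fields $w_1,\dots,w_n$, with $w_k$ defined near this set.

We need $w_1,\dots,w_\nu$ on the lower part of $M$ as well. The set $\{\varphi\le\nu-\frac14\}$ has homotopy dimension less than $\nu$, so it carries an orthonormal $2\nu$-frame. Compare the first $\nu$ vectors of this frame with $w_1,\dots,w_\nu$ on $H=\varphi^{-1}(\nu-\frac12)$. The Stiefel manifold of $\nu$-frames is $(n-\nu-1)$-connected. Hence the two frames are homotopic off an arbitrarily thin regular neighbourhood $H_1$ of a polyhedron $\Gamma\subset H$ of dimension $\nu-1$.

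Let $H_0\subset H$ be the open set of points whose orbits start at Morse index greater than $n-\nu$. Push $\Gamma$ off the discs $D_p\cap H$, and then put it in general position. We may then assume that $\bar H_1\subset H_0$, and that $\bar H_1$ misses the orbits in (F2) and (F3).

Let $\mathcal B$ be a short flow box just above $H_1$. Using the homotopy of frames, we redefine $w_1,\dots,w_\nu$ as a frame on all of $M\setminus\mathcal B$. Below $H$ we also have the remaining vectors $w'_1,\dots,w'_\nu$ of the lower frame. Put
\[
F_-=\langle w_1,\dots,w_c\rangle,\qquad F_+=\langle w_{c+1},\dots,w_\nu\rangle,
\]
\[
U_k=\begin{cases}\langle w_{c+1},\dots,w_{c+s(k)}\rangle,&k\le n-m,\\
\langle w_1,\dots,w_{u(k)}\rangle^\perp,&k>n-m.\end{cases}
\]
The bundle $U_k$ has rank $s(k)$ and is defined on $\{\varphi\ge k-\frac34\}\setminus\mathcal B$. These bundles are nested wherever they are defined.

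Choose a metric connection, flat near the zeros, for which all the frame fields are parallel on their domains. Let $P_k$ be the orthogonal projection onto $U_k$. Let $\chi_k$ be a partition of unity on $[0,n]$ with $\chi_k$ supported in $(k-\frac34,k+\frac34)$. Define a linear flow over the given flow by
\begin{equation}\label{linflow}
\nabla_tv=\Bigl(I-2\sum_k\chi_k(\varphi)P_k\Bigr)v,
\end{equation}
extending the connection and the coefficient arbitrarily over $\mathcal B$.

Consider an orbit that avoids $\mathcal B$ and ends at Morse index $k$. Along it the splitting $U_k\oplus U_k^\perp$ is invariant. The first summand is contracted at the start, and the second is expanded at the end. Hence there is no nonzero bounded solution. In the same way,
\begin{equation}\label{thin}
E^-\subset F_-\quad\text{on the orbits in (F2).}
\end{equation}

\subsection{The remaining homoclinic solutions}
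Transport $U_{n-\nu}^\perp$ by \eqref{linflow} from the level $n-\nu+\frac12$ down to $H_0$. This gives a bundle $F^{\rm in}\supset E^-$ of rank $\nu+c$. On $H$ we have $E^+\subset F_+$, and $F^{\rm in}\cap F_+=0$ on $H_0\setminus H_1$.

As in the singularity approach to bundle morphisms \cite{Koschorke}, perturb \eqref{linflow} in $\mathcal B$ so that the map $F^{\rm in}\to TM/F_+$ is generic. Since $n$ is large, its kernel has dimension at most one. It is a line bundle $\ell$ over a closed submanifold $\Sigma\subset H_1$ of dimension $\mu=2\nu-2$, and it is zero elsewhere.

Near $\Sigma$ choose a subbundle $F'\subset F^{\rm in}$ complementary to $\ell$, and a complement $Q$ of $F'\oplus F_+$. The line $F^{\rm in}\cap(F_+\oplus Q)$ is a graph over a line in $F_+$, which we again call $\ell$. Its slope vanishes transversally on $\Sigma$, so half the slope can serve as a tubular coordinate $z\in\operatorname{Hom}(\ell,Q)$. After a shear we obtain
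\begin{equation}\label{model}
TM=\ell\oplus F'\oplus F''\oplus Q,\qquad
F^{\rm in}=\graph(z)\oplus F',\qquad F_+=\graph(-z)\oplus F'',
\end{equation}
with all four summands pulled back from $\Sigma$. Extend these coordinates, by the flow and by \eqref{linflow}, to a short flow box below $H$ with time coordinate $t$.

Split $Q=Q_0\oplus\dots\oplus Q_{\mu+1}$, with $\rk Q_0=m$ and $\rk Q_j=2$ for $1\le j\le\mu$. Choose a self-indexing Morse function on $\Sigma$ with a standard descending field. Choose metric connections on all summands, flat near the critical points. Let $\rho_j$ be a function on $\Sigma$ that equals $1$ near the critical points of Morse index less than $j$, and $-1$ near the others. Let $X_0$ be the field on $\operatorname{Hom}(\ell,Q)$ that covers the descending field and satisfies $\nabla_tz_j=-\rho_jz_j$.

We choose cut-off functions as follows.
\begin{itemize}
\item $\kappa(t)\ge0$ has compact support, and $1-\kappa$ has exactly two zeros $t_-<t_+$, near which it is affine with slopes $-1$ and $1$, respectively.
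\item $\chi(z)$ equals $1$ near $z=0$.
\item $\eta=\eta_1(z)\eta_2(t)\ge0$ has compact support in the box and equals $1$ on the support of $\chi\kappa$.
\item $\theta(t)\ge0$ is nonzero and supported in $(t_-,t_+)$, and $\rho(t)$ equals $1$ near $t_-$ and $-1$ near $t_+$.
\end{itemize}
Replace the vector field in the box by $(1-\chi\kappa)\partial_t+\eta X_0$. Writing $v=\alpha+v'+v''+\sum v_j$ according to \eqref{model}, replace the linear flow by
\begin{equation}\label{device}
\nabla_t\alpha=\eta\rho\,\alpha,\qquad\nabla_tv'=\eta v',\qquad\nabla_tv''=-\eta v'',\qquad
\nabla_tv_j=\eta\,(\rho_jv_j+\theta\,z_j\alpha).
\end{equation}
The new zeros lie at $z=0$ and $t=t_\pm$ over the critical points of $\Sigma$, and they have standard form.

\begin{lemma}\label{formal}
The time-one map $f$ and the time-one cocycle $a$ have the following properties.
\begin{itemize}
\item[(i)] The cocycle $a$ is quasi-hyperbolic and homotopic to $Df$.
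\item[(ii)] The pair $(f,a)$ is graded, with the graphs $Y_k$ and the other zeros as Morse sets.
\item[(iii)] At each new zero, the Morse index and the stable rank of $a$ lie between $m$ and a bound independent of $n$. Some orbit ending there has $\dim E^-\le\nu+c$.
\end{itemize}
\end{lemma}
\begin{proof}
A half-orbit that stays in the box has $\int\eta=\infty$, since otherwise $t$ would be unbounded. It therefore projects to a bounded half-orbit of $X_0$, and it converges to a new zero.

Let $v$ be a bounded solution along an orbit that meets the box. It lies in $F^{\rm in}$ at the entrance and in $F_+$ at the exit, whenever these exist. Hence $v'=v''=0$.

Suppose that $\alpha=0$. Then each $v_j$ vanishes at an entrance or exit, and so vanishes identically. On an orbit between two new zeros, each $Q_j$ is contracted at the start or expanded at the end. In all cases $v=0$.

Suppose that $\alpha\ne0$. An orbit with $z=0$ starts at $t_+$ or ends at $t_-$, which would make $\alpha$ unbounded. So some $z_j\ne0$. The unit vector along $z_j\alpha$ is parallel. Let $h$ be the component of $v_j$ along it, multiplied by $\exp(-\int\eta\rho_j)$. By \eqref{device}, $h$ is nondecreasing. By \eqref{model}, it is positive at an entrance and negative at an exit.

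If the orbit starts at a new zero, then $\rho_j=-1$ there because $z_j\ne0$, and boundedness gives $h=0$ initially. Likewise $h=0$ eventually if it ends at a new zero. The only possibility is therefore an orbit between two new zeros with $h\equiv0$. Since $\alpha$ is bounded, this orbit goes from $t_-$ to $t_+$. It stays in the invariant set $\{\eta_1>0\}$, so it passes through $\{\eta\theta>0\}$, where $h$ increases strictly. This is a contradiction.

The other orbits either avoid $\mathcal B$ or meet $H$ where $F^{\rm in}\cap F_+=0$. Thus $a$ is quasi-hyperbolic. Both $a$ and $Df$ are time-one maps of linear flows over the same flow, so they are homotopic. This proves (i).

Over a critical point of Morse index $i$, the index of $a$ is $\nu+c-1+\sum_{j>i}\rk Q_j$ at $t_+$, and one more at $t_-$. An orbit between new zeros either lowers $i$, or has $z=0$ and goes from $t_+$ to $t_-$. In both cases the index increases. Orbits entering the box start at index at most $\nu+c$. Orbits leaving it end at stable rank less than $10c$, whereas the new zeros have stable rank at least $\nu-c-1+m$. This gives (ii) and the bounds in (iii).

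Finally, a stable ray in the direction $z_{\mu+1}$ leaves the box in backward time. Along it, $\dim E^-\le\rk F^{\rm in}=\nu+c$.
\end{proof}

We designate such a ray at each new zero.

\section{Proof of Theorem \ref{main}}
We start from the pair of Lemma \ref{formal} and insert plugs one at a time. Each support is chosen so small that it misses the earlier Morse sets not being replaced, the earlier sets $Y\times\varepsilon\mathcal D$, and all orbits in (F2) and designated orbits whose closures miss the set being replaced.

\subsubsection*{Step 1: Making the graphs hyperbolic}
Let $k\in\mathcal I$, and let $p\in Y_k$ have Morse index $k$. Regard the zeros in $Y_k$ temporarily as separate Morse sets. Insert the plug of Proposition \ref{circle} in the stable space $\R^5\subset N_k$ of $p$. Its cone surrounds $e_p$, and its given rays are the edges ending at $p$.

Take $T_1=F_-$, $T_3=0$ and $T_4=U_k$. The set $\mathcal Z$ in (I4) is the local part of $D_p$, so (I4) follows from \eqref{thin}. In a parallel frame at $p$, the cocycle $a$ is constant and diagonal. We keep this matrix except very near $J$, where we lower to $1/\lambda$ all entries on the orthogonal complement of
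\[
F_J=\langle w_1,\dots,w_c,w'_1,\dots,w'_{k+2-c}\rangle.
\]
Lemma \ref{insert} applies. On $J$ both the new cocycle and the derivative have index $k+2>c$, and they are admissibly homotopic there.

Do this at every such $p$. Let $Y'_k\subset N_k$ consist of the attractors $\mathcal A$, the zeros of Morse index $k+1$, and the edges, which now end in the attractors. By Lemma \ref{insert}, the new pair is graded when $Y_k$ is replaced by $Y'_k$ and the sets $J$.

For the derivative, both ends of every edge have index $k+1$, and the stable and unstable spaces are transverse along the edge. Hence $Y_k'$ is a hyperbolic set. Reversing the sign of a ray in Proposition \ref{circle} reverses the transport of the orientation of the stable bundle along that edge. We choose the signs so that this bundle is orientable.

Collapsing the attractors turns $Y'_k$ into a graph, and $H^1(\mathcal A;\Z/2)=0$. So $Y'_k$ has no cohomology above degree one, and the map acts trivially on $H^*(Y'_k;\Z/2)$. In particular, the stable bundle in $N_k$ is trivial.

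After treating all $k\in\mathcal I$, replace the map and the cocycle by their fourth powers. Then (I5) holds in all the insertions below.

\subsubsection*{Step 2: Raising the index of the graphs}
Near $Y_k'$ the product structure (F1) is intact. Take
\[
T_1=\langle w_1,\dots,w_c,w'_1,\dots,w'_\nu\rangle,\qquad T_3=0,\qquad T_4=U_k.
\]
The insertions of Step 1 preserve $\mathcal Z_k$, which contains the set $\mathcal Z$ of (I4). An orbit in $\mathcal Z\setminus Y'_k$ therefore starts either in a set $J$, in which case $E^-=F_J$, or as in (F2), in which case $E^-\subset F_-$. Thus (I4) holds.

Apply Lemma \ref{match} with a plug of type II and
\[
r=\nu+c,\qquad\sigma=s(k)-4,\qquad d=u(k)-k-1.
\]
The condition $d\ge m(r+2)$ holds for large $n$.

\subsubsection*{Step 3: The remaining zeros}
Let $p$ be a new zero from Lemma \ref{formal}, or one of the remaining original zeros of Morse index at most $k_*$. Denote its Morse index by $k$, its index for $a$ by $u$, and put $s=n-u$. Let $r=\nu+c$ for a new zero and $r=u(n)=2m$ for an original one.

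In a parallel frame near $p$, the cocycle is scalar on its expanding space and on its contracting space. Along the designated orbit, $E^-$ projects injectively onto a constant subspace of the expanding space, of dimension at most $r$. Choose $T_1$ of rank $r$ containing this subspace, and let $T_2$ be its orthogonal complement in the expanding space. Then (I4) holds for the designated ray.

If $k\ge m$, use Lemma \ref{match} with a plug of type II and
\[
N=\R^{k-m},\qquad\sigma=s,\qquad d=u-k.
\]
For an original zero, $d\ge2c=m(r+2)$ by \eqref{room}. For a new zero, $d\ge m(r+2)$ for large $n$ by Lemma \ref{formal}(iii).

If $k<m$, use a plug of type I with
\[
N=\R^k,\qquad\sigma=s-m+1,\qquad d=u-k-1,\qquad T_4=\langle w_{c+1},\dots,w_{c+\sigma}\rangle,
\]
and let $T_3$ be the orthogonal complement of $T_4$ in $U_k$. We treat these zeros in order of decreasing $k$, so that the orbits leaving $p$ are still unchanged. On them $E^+\subset U_{k-1}\subsetneq T_4$, which gives (I3). For $k=0$, condition (I3) is vacuous.

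The zeros of Morse index greater than $k_*$ are treated in the same way for the inverse map and cocycle, with the roles of $u$ and $s$ exchanged. For the top $m$ levels we take $T_4=\langle w_1,\dots,w_\sigma\rangle$.

We leave the minimum and then the maximum until last. Each designated orbit is then unchanged when it is used, except for that of the maximum, which by then ends in the plug at the minimum. This orbit differs from the designated orbit of the minimum, so we may assume that it ends in a visible set. By the proof of Lemma \ref{insert}, its new space $E^+$ is contained in the old one. Hence (I4) holds for the last insertion as well.

\subsubsection*{Step 4: Conclusion}
We now have a graded pair $(f,a)$, where $f$ is isotopic to the identity and $a$ is quasi-hyperbolic and homotopic to $Df$. The Morse sets lie in finitely many disjoint compact sets $P$, each equal to a set $J$ or of the form $Y\times\varepsilon\mathcal D$. On each $P$ there is an admissible homotopy from $Df$ to $a$. In particular, $f$ itself is graded.

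On $P$, the local homotopy and the global one differ by a loop of bundle automorphisms. Since $\pi_2GL(n,\R)=0$ and $P$ has no cohomology above degree one, this loop is classified by an element of $H^0(P;\Z/2)$. Where that element is nonzero, append to the local homotopy a full rotation in a trivial two-plane of $T_4$. This is admissible because $\|a|_{T_4}\|<1$.

The two homotopies are now homotopic on $P$ relative to their ends. By homotopy extension there is a global homotopy from $Df$ to $a$ that restricts to the local ones, and it is therefore admissible. Theorem \ref{real} yields a quasi-Anosov diffeomorphism isotopic to $f$.

All lower bounds imposed on $n$ depend only on $m$. A disconnected manifold is treated one component at a time.\qed

\section{Concluding remarks}
\begin{itemize}
\item The proof gives a large value of $n_0$, and we have not tried to reduce it. Some bound is necessary, since Theorem \ref{main} fails in dimensions two and three \cite{Hiraide,Lewowicz,FRH}. We do not know the least possible value.
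\item Our diffeomorphisms have wandering points and hyperbolic sets of different indices. The construction says nothing about Anosov diffeomorphisms or about transitive expansive maps.
\item We have treated only the isotopy class of the identity. Theorem \ref{real} applies in any class, but the construction of Section 6 uses a flow. It is natural to ask whether every isotopy class contains a quasi-Anosov diffeomorphism when the dimension is large.
\end{itemize}

\end{document}
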